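\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{theorem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\an}{{\rm an}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
{\theorembodyfont{\rmfamily} \newtheorem{rmk}[thm]{Remark}}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\Box$\vspace{.5cm}}
\numberwithin{equation}{section}

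\title{Complex hyperbolic manifolds whose solvable covers are all congruence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Consider an arithmetic lattice in $\SU(n,1)$ defined by a Hermitian form in at least four variables over a division algebra that ramifies above a prime $p$. We show that the maximal prime-to-$p$ quotient of its congruence kernel is finite. If the algebra ramifies above two primes, then the congruence kernel has a perfect open subgroup. Thus there are lattices of real rank one that have the congruence subgroup property for all solvable quotients.
\end{abstract}

\section{Introduction}

An arithmetic group has an evident supply of finite quotients, obtained by reduction modulo ideals, and the congruence subgroup problem asks how many others it has. The answer is measured by the \emph{congruence kernel} $C$, the kernel of the map from the profinite completion to the congruence completion. Serre \cite{Ser} conjectured that $C$ is finite in real rank at least two and infinite in real rank one; see \cite{PR2} for a survey. In rank one, the standard way to confirm this is to find a congruence subgroup with positive first Betti number, as was done by Millson \cite{Mil}, Kazhdan \cite{Kaz} and Shimura \cite{Shi}. Another way, due to Lubotzky \cite{Lub1}, is to find one whose pro-$\ell$ completion is too large to be $\ell$--adic analytic. Both methods show that $C$ has an infinite prosolvable quotient. As far as we know, no rank one lattice has been shown to lack such a quotient.

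The arithmetic lattices in $\SU(n,1)$ come from Hermitian spaces $(V,h)$ over division algebras $D$ whose center is a CM field. We say that such a lattice is of \emph{first type} if $D$ is commutative and of \emph{second type} otherwise. The results of Kazhdan and Shimura concern the first type. Douba, McReynolds, Paupert and Vittore \cite{DMPV} recently showed that for $n=2$ the two types are distinguished by their closed geodesics, and they list the congruence subgroup problem among the basic open questions about the second type. We prove that in higher dimensions a large class of second-type lattices has a substantial part of the congruence subgroup property.

\begin{thm}\label{Main}
Let $G=\SU(V,h)$ define arithmetic lattices of second type in $\SU(n,1)$, and suppose that $\dim_D V\geqslant 4$. Then the congruence kernel $C$ of $G$ has an open normal subgroup $C_0$ with the following property: if $D$ ramifies above the rational prime $p$, then every nontrivial finite continuous quotient of $C_0$ has order divisible by $p$.

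In particular, if $D$ ramifies above two distinct rational primes, then $C_0$ is topologically perfect, and the maximal prosolvable quotient of $C$ is finite.
\end{thm}

The definitions are recalled in Section~\ref{AlgPrelim}. These lattices are cocompact. The second part of the theorem applies to infinitely many commensurability classes whenever $n=7$, or $n\geqslant 9$ and $n+1$ is composite. By a \emph{congruence subgroup of} an arithmetic group $\Gamma_0$ we mean its intersection with a compact open subgroup of $G(\A_f)$.

\begin{cor}\label{Solvable}
In the setting of Theorem~\ref{Main}, suppose that $D$ ramifies above two distinct rational primes. Then $G$ has a torsion-free arithmetic subgroup $\Gamma_0$ such that, for every congruence subgroup $\Gamma$ of $\Gamma_0$:
\begin{itemize}
\item[(i)] the kernel of any homomorphism from $\Gamma$ to a finite solvable group is a congruence subgroup of $\Gamma_0$;
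\item[(ii)] $H_1(\Gamma,\Z)$ is finite and equals the abelianization of the closure of $\Gamma$ in $G(\A_f)$;
\item[(iii)] for every prime $\ell$, the pro-$\ell$ completion of $\Gamma$ is $\ell$--adic analytic.
\end{itemize}
\end{cor}

As in higher rank, control of the congruence kernel gives a superrigidity theorem.

\begin{cor}\label{Rigid}
In the setting of Theorem~\ref{Main}, suppose that $D$ ramifies above $p$. Let $F$ be the field of definition of $G$, let $K<G(\A_f)$ be compact and open, and let $k$ be a number field. If $N<[k(\zeta_p):k]$, then every homomorphism $G(F)\cap K\to{\rm GL}_N(k)$ agrees on a finite-index subgroup with a $k$--rational representation of ${\rm Res}_{F/\Q}G$.
\end{cor}

For $k=\Q$ the condition is $N<p-1$, and $p$ can be taken arbitrarily large with $n$ fixed.

The earlier results in this direction are of three kinds. Rogawski \cite{Rog} and Clozel \cite{Clo} used automorphic forms to prove the vanishing of the first \emph{rational} cohomology for congruence subgroups of certain second-type lattices. With torsion coefficients, vanishing is known after localizing at suitably generic systems of Hecke eigenvalues, by Emerton--Gee \cite{EG}, Boyer \cite{Boy} and Caraiani--Scholze \cite{CS}. Finally, Klingler \cite{Kli1,Kli2} proved rigidity theorems for fake projective planes and for Kottwitz's lattices, for representations of dimension at most $n+1$. Theorem~\ref{Main} involves no localization and applies to nonabelian quotients.

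We do not decide whether $C$ is finite. Its finiteness would contradict Serre's conjecture, and would produce a hyperbolic group that is not residually finite \cite{Lub2}. What the theorem shows is that, when $D$ ramifies above two primes, the conjecture can hold only if $C_0$ has nonabelian simple quotients, each of order divisible by every prime above which $D$ ramifies. Our method also does not apply when $n=2$; see Remark~\ref{Limits}.

The proof of Theorem~\ref{Main} has an algebraic part and a geometric part. Fix a place $v\mid p$ at which $D$ ramifies. The local group $G_v$ permutes the open normal subgroups of $C$. We first show that those fixed by $G_v$ have bounded index (Proposition~\ref{Bounded}). This is a question about a higher-rank $S$--arithmetic group, and we answer it by the method of Kneser \cite{Kne}, as developed by Rapinchuk and Tomanov (see \cite{PR2,Tom}). The main new point is that $G_v$ fixes every open normal subgroup of index prime to $p$ (Theorem~\ref{Invariance}). To see this we view the ball quotients as $p$--adic analytic spaces. On a certain ordinary locus, unipotent Hecke translations are homotopic to the identity through polydiscs. Because $D$ ramifies at $v$, that locus is cut out at infinite level by fewer than $n$ equations, and so it satisfies a Lefschetz theorem.

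The homotopy is the action of a formal group on the ordinary locus studied by Caraiani--Scholze \cite{CS} and Howe \cite{How}. The use of Hodge--Tate maps as approximate sections of an ample bundle is due to Scholze \cite{Sch}. The idea of relating $S$--arithmetic groups to the reduction of Shimura varieties goes back to Ihara \cite{Iha}.

\section{Geometric preliminaries}

\subsection{Covers of polydisc bundles}

Analytic spaces are taken in the sense of Berkovich \cite{Ber}, over complete extensions of $\Q_p$. A \emph{cover} of a scheme or of an analytic space is a finite \'etale morphism. It is \emph{split} if it is a disjoint union of copies of the base. A \emph{geometric point} has values in a complete algebraically closed field $\Bbbk$, whose valuation ring we denote by $\cO_\Bbbk$.

\begin{lem}\label{Germ}
Let $P\to S$ be a cover of a compact Hausdorff analytic space and let $Z\subset S$ be a closed subset. Let $\Sigma$ be an open and closed subset of the preimage of $Z$ that has degree one over each point of $Z$. Then $\Sigma$ extends to a section of $P$ over an open neighborhood of $Z$.
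\end{lem}

\Pf The set $\Sigma$ and its complement in the preimage of $Z$ are compact, so they have disjoint open neighborhoods $O,O'$ in $P$. Since $P\to S$ is closed, $Z$ has an open neighborhood $W$ whose preimage lies in $O\cup O'$. The part of $O$ over $W$ is a cover of $W$. Its degree is locally constant and equals one on $Z$, so it equals one after shrinking $W$.
\EPf

\begin{lem}\label{Discs}
\quad
\begin{itemize}
\item[(a)] Let $q\colon B\to S$ be a bundle of closed polydiscs with zero section $o$, trivial over each member of a finite affinoid covering of $S$. If a cover $P\to B$ is split over every geometric fiber of $q$, then $P\cong q^*o^*P$.
\item[(b)] Over an algebraically closed field, every Galois cover of a closed polydisc of degree prime to $p$ is split.
\end{itemize}
\end{lem}

\Pf (a) The cover $I={\rm Isom}(q^*o^*P,P)$ is split over the geometric fibers and has a tautological section along $o$. We must extend this section to $B$. Extensions are unique because the geometric fibers are connected, so we may work locally and assume that $S$ is affinoid. Let $s\in S$. The component of $I|_{q^{-1}(s)}$ containing the tautological point is geometrically connected, as it has a rational point, and so it has degree one. By Lemma~\ref{Germ} it extends to a section over a neighborhood of $q^{-1}(s)$. This neighborhood contains $q^{-1}(S')$ for some neighborhood $S'$ of $s$. After shrinking $S'$, the section is the tautological one along $o$.

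(b) In dimension one this is Theorem~6.3.3 of \cite{Ber}. The general case follows from (a) by induction on the dimension.
\EPf

\subsection{Approximate sections of ample bundles}

The next lemma replaces a section that is known only modulo a power of $p$ by an algebraic one. It is an elementary instance of the lifting of semiampleness from the special fiber; compare \cite{Sch,Wit}.

\begin{lem}\label{Approx}
Let $\cX$ be an integral, flat, projective scheme over the ring of integers of a finite extension of $\Q_p$, with generic fiber $X$. Let $\cL$ be an ample, globally generated line bundle on $\cX$, and let $s\in H^0(\cX,\cL/p^{i+1})$. Then there are $M\geqslant 1$ and $\sigma\in H^0(X,\cL^M)$ such that every zero $x\in X^{\an}$ of $\sigma$ satisfies $|s(x)|\leqslant |p|^i$.
\end{lem}

Here $|\cdot|$ is the norm defined by the model $\cL$, evaluated on any local lift of $s$.

\medskip

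\Pf Choose local lifts $s_\alpha$ of $s$. Let $\mathcal I$ be the ideal such that $\mathcal I\cL$ is locally generated by $s_\alpha$ and $p^i\cL$. Let $\cX'$ be the blow-up of $\mathcal I$, which again has generic fiber $X$, and let $\cM$ be the line bundle $\mathcal I\cL$ on $\cX'$. Since $p^{i+1}\cL\subset p\cM$, the $s_\alpha$ define a global section of $\cM/p$. Together with $p^iH^0(\cX,\cL)$ it generates $\cM/p$, so $\cM$ is nef on the special fiber.

Choose $b\geqslant 1$ such that $\mathcal N=\mathcal I\cL^b$ is ample on $\cX'$. By Fujita's vanishing theorem \cite{Fuj} on the special fiber and Nakayama's lemma, there is $c$ such that $H^1(\cX',\mathcal N^c\otimes\cM^l)=0$ for all $l\geqslant0$. With $e=i(b-1)c$ we have
$$
p^e(\mathcal N^c\otimes\cM^l)\subset\cM^{l+bc}\subset\mathcal N^c\otimes\cM^l .
$$
Hence $p^e$ kills $H^1(\cX',\cM^M)$ for all $M\geqslant bc$.

Take $M=p^a\geqslant bc$ with $a\geqslant e$. Then $s_\alpha^M-s_\beta^M\in p^{a+1}\cM^M$. Thus the cocycle $(s_\alpha^M-s_\beta^M)/p$ is $p^a$ times a cocycle, and is therefore a coboundary. It follows that there is $\sigma\in H^0(\cX',\cM^M)$ with $\sigma\equiv s_\alpha^M$ modulo $p\cM^M$. If $|s(x)|>|p|^i$, then $s_\alpha$ generates $\cM$ at the reduction of $x$, and so $\sigma(x)\neq0$.
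\EPf

We will combine this with the following form of Bertini's theorem (Theorem~2.1 of \cite{FL}).

\medskip

{\bf Fact:} On an irreducible projective variety of dimension $n$ over an algebraically closed field, the common zero set of at most $n-1$ sections of positive powers of an ample line bundle is nonempty and connected.

\section{Arithmetic lattices of second type in $\SU(n,1)$}\label{AlgPrelim}

\subsection{The groups and their congruence kernels}\label{Groups}

Our reference for algebraic groups over number fields is \cite{PlR}. Let $F$ be a totally real field and $E$ a totally imaginary quadratic extension of $F$. Let $D$ be a central division $E$--algebra of degree $d\geqslant2$ with an involution $\tau$ inducing the nontrivial automorphism of $E/F$. Let $V$ be a right $D$--vector space of dimension $m$ with a nondegenerate $\tau$--Hermitian form $h$. Put $n+1=md$ and $G=\SU(V,h)$. We assume that $G_w=G(F_w)$ is $\SU(n,1)$ at one real place $w$ and is compact at the others. The form $h$ is anisotropic, since an isotropic $D$--line would give a totally isotropic subspace of $\C^{n,1}$ of dimension $d$. So the arithmetic subgroups of $G(F)$ are cocompact lattices in $\SU(n,1)$.

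A place $v$ of $F$ is \emph{ramified} if $D\otimes_FF_v$ is not a matrix algebra over $E\otimes_FF_v$. Ramified places exist, and they are finite and split in $E$. At such a place
\begin{equation}\label{Local}
G_v\cong{\rm SL}_r(\Delta),\qquad r\delta=n+1,\qquad r\geqslant m,\qquad \delta\geqslant2,
\end{equation}
where $\Delta$ is a central division $F_v$--algebra of degree $\delta$. For given $E$, $d$ and $m$, any nonempty finite set of split places occurs as the set of ramified places. For example, take $E=\Q(i)$, $m=4$ and $D=D_0\otimes E$, where $D_0$ is the rational quaternion algebra ramified at $5$ and $13$. This gives lattices in $\SU(7,1)$ to which Corollary~\ref{Solvable} applies.

Let $\A_f$ be the finite adeles of $F$, and let $\widehat G$ be the completion of $G(F)$ with respect to its arithmetic subgroups. Strong approximation gives an exact sequence
$$
1\longrightarrow C\longrightarrow\widehat G\longrightarrow G(\A_f)\longrightarrow1 ,
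$$
which defines the profinite group $C$. For a small compact open subgroup $K<G(\A_f)$, the quotient $X_K=(G(F)\cap K)\backslash{\rm H}^n_\C$ is a smooth projective variety. Its \'etale fundamental group is the preimage of $K$ in $\widehat G$, and these preimages intersect in $C$. Hence the category of finite continuous $C$--sets is the direct limit of the categories of covers of the $X_K$.

The group $G(\A_f)$ acts on isomorphism classes of finite $C$--sets in two ways: through conjugation in $\widehat G$, and through Hecke translations of the tower $(X_K)$. The two actions have open stabilizers and agree on the dense subgroup $G(F)$, so they coincide. We call an open normal subgroup of $C$ \emph{$v$--invariant} if it is fixed by $G_v$.

\subsection{Inverting a ramified place}

Fix a ramified place $v$, and let $S$ consist of $v$ and the real places. Completing $G(F)$ with respect to its $S$--arithmetic subgroups gives
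$$
1\longrightarrow C^{S}\longrightarrow\widehat G^{S}\longrightarrow G(\A_f^v)\longrightarrow1,
$$
where a superscript $v$ on a ring of adeles means that the place $v$ is omitted. The following proposition is an adaptation of \cite{Kne,Tom}. We include a proof in order to allow an arbitrary algebra $D$.

\begin{prop}\label{Kneser}
If $m\geqslant4$, then $C^S$ is finite.
\end{prop}

\Pf Let $\cO_S$ be the ring of $S$--integers of $F$, let $R\subset D$ be a $\tau$--stable $\cO_S$--order, and let $L\subset V$ be a free $R$--lattice with $h(L,L)\subset R$. Let $K_w$ be the stabilizer of $L_w$ in $G_w$ for finite $w\neq v$, and put $K_w=G_w$ for real $w$. Let $\Gamma$ be the stabilizer of $L$ in $G(F)$. We call $h(x,x)$ the \emph{length} of $x$. Fix $a\in L-\{0\}$, let $\Gamma_a$ be its stabilizer, and let $\cS$ be the variety of vectors with the same length as $a$. The main task is to prove:
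\begin{equation}\label{Claim}
\text{for every finite-index normal subgroup $\Gamma_1<\Gamma$, the group $\Gamma_1\Gamma_a$ is congruence.}
\end{equation}

Since $h$ is anisotropic, vectors of $V$ are independent exactly when their Gram matrix is invertible. If $W\subset V$ has dimension at least $2$, then $\SU(W)$ is noncompact at $v$. Its rational points are then dense in its $\A^v$--points, real places included. This has two standard consequences.
\begin{itemize}
\item[(H1)] Two independent pairs in $V$ that are $K_w$--equivalent for all $w\neq v$ are $\Gamma$--equivalent. Indeed, the transporter is a torsor under $\SU(W)$, where $W$ is the orthogonal complement of one of the pairs. It has a rational point by the Hasse principle, and then an integral one by strong approximation.
\item[(H2)] If $\dim W\geqslant2$, then the variety of vectors of $W$ of a given nonzero length has its rational points dense in its $\A^v$--points. Indeed, it is homogeneous under $\SU(W)$ with semisimple simply connected stabilizer, and it has points over $F_v$. So it satisfies the Hasse principle \cite{Bor}, and $\SU(W)(\A^v)$ is transitive on its $\A^v$--points.
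\end{itemize}

As $\Gamma_1$ is Zariski dense, we can choose $c\in\Gamma_1a$ independent of $a$. Choose a finite set $\Sigma$ of places, containing the real ones but not $v$, and call the places outside $\Sigma\cup\{v\}$ \emph{good}. We take $\Sigma$ so large that each good $w$ is odd and unramified in $E$, $R_w$ is a matrix ring over the integers of $E\otimes F_w$, and both $L_w$ and the submodules spanned by $a$ and by $a,c$ are unimodular. At a good place, free unimodular Hermitian $R_w$--modules $M$ are classified by their rank. Call a vector of $M$ \emph{primitive} if it is part of a basis. Then:
\begin{itemize}
\item[(L1)] If ${\rm rank}\,M\geqslant2$, then $M$ has primitive vectors of every Hermitian length, because it contains a hyperbolic plane.
\item[(L2)] If ${\rm rank}\,M\geqslant3$, then $\SU(M)$ is transitive on primitive vectors of a given length. For ${\rm U}(M)$ this is Witt's theorem \cite{Rei}. So every primitive vector lies in a hyperbolic plane, whose complement can be used to correct the reduced norm.
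\item[(L3)] If ${\rm rank}\,M\geqslant3$, then each vector of $M$ is orthogonal to a vector of any prescribed invertible length. Indeed, each vector is a multiple of a primitive one, and so lies in a hyperbolic plane.
\end{itemize}
We call a pair $(x,y)$ in $L_w\cap\cS$ primitive if the projection of $y$ to $x^\perp$ is primitive. By (L2), applied twice, primitive pairs with the same Gram matrix are $K_w$--equivalent.

Put $F_\Sigma=\prod_{w\in\Sigma}F_w$ and $K_\Sigma=\prod_{w\in\Sigma}K_w$. Let $\Omega$ be the set of $(x_1,x_2)\in\cS(F_\Sigma)^2$ for which there is $y$ such that $(x_1,y)$ and $(x_2,y)$ lie in $K_\Sigma(a,c)$ and the Gram matrix of $(x_1,x_2,y)$ is invertible. At such a $y$, the map $y\mapsto(h(x_1,y),h(x_2,y),h(y,y))$ is a submersion. Also, $K_\Sigma(a,c)$ is open among the pairs with the Gram matrix of $(a,c)$. So $\Omega$ is open. It contains $(a,b)$ for $b=ga$, where $g$ is a generic element of $K_\Sigma$ fixing $c$: take $y=c$. Fix such a $b$.

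\medskip

\emph{Step 1. If $x_1,x_2\in L\cap\cS$ and the pair $(x_1,x_2)$ lies in $\Omega$ and is primitive at all good places, then $\Gamma_1x_1=\Gamma_1x_2$.}

Consider the variety of $y\in\cS$ with $h(x_1,y)=h(x_2,y)=h(a,c)$. It is a translate of a variety as in (H2), with $W=\langle x_1,x_2\rangle^\perp$. The prescribed length is nonzero by the last condition defining $\Omega$.

This variety has a point in $L_w$ for each good $w$. To see this, apply (L1) to the complement of $a,c$ in $L_w$. We obtain $x'\in L_w\cap\cS$ with $h(a,x')=h(x_1,x_2)$ and $h(x',c)=h(a,c)$, whose projection to that complement is primitive. Then $(a,x')$ is primitive, so $g(a,x')=(x_1,x_2)$ for some $g\in K_w$, and $gc$ is the required point.

By (H2), the variety has a point $y\in L$ such that both pairs $(x_i,y)$ lie in $K_\Sigma(a,c)$. At a good place these pairs have the unimodular Gram matrix of $(a,c)$, so they are $K_w$--equivalent to $(a,c)$. By (H1) they are $\Gamma$--equivalent to $(a,c)$. Since $c\in\Gamma_1a$ and $\Gamma_1$ is normal, we get $y\in\Gamma_1x_1\cap\Gamma_1x_2$.

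\medskip

\emph{Step 2. If $x\in\Gamma a$ is independent of $a$ and $(x,b)\in\Omega$, then $x\in\Gamma_1a$.}

By Step 1, it suffices to find $y\in L\cap\cS$ such that $(a,y)$ and $(x,y)$ lie in $\Omega$ and are primitive at all good places. Let $\Sigma'$ be the finite set of good places where the Gram matrix of $(a,x)$ is not unimodular. For $w\in\Sigma'$, apply (L3) in $a^\perp$ to find $y_w\in L_w\cap\cS$ orthogonal to $a$ and $x$. Then $(a,y_w)$ and $(x,y_w)$ are primitive. By (H2) there is $y_1\in L\cap\cS$ that is independent of $a,x$, close to $b$ at $\Sigma$, and close to $y_w$ for $w\in\Sigma'$.

Write $y_1=y_0+y'$ with $y_0\in\langle a,x\rangle$ and $y'\in W=\langle a,x\rangle^\perp$. At the good places outside $\Sigma'$, both summands are integral and $L_w\cap W_w$ is unimodular of rank at least $2$. For almost all of these places the length of $y'$ is a unit, so that every integral vector of that length is primitive. By (L1) and (H2), there is therefore $y''\in W$ of the same length as $y'$ that is close to $y'$ at $\Sigma\cup\Sigma'$, and is integral and primitive at all other good places. Take $y=y_0+y''$.

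\medskip

The group $\Gamma$ is dense in $K_\Sigma$. By Step 2, its subgroup $\Gamma_1\Gamma_a$ contains a nonempty set that is open in the topology induced from $K_\Sigma$. So $\Gamma_1\Gamma_a$ is the intersection of $\Gamma$ with an open subgroup of $K_\Sigma$. The real factors of $K_\Sigma$ are connected, and (\ref{Claim}) follows.

Letting $\Gamma_1$ vary, we see that $C^S$ lies in the closure of $\Gamma_a$. Hence it commutes with the infinite group $\SU(aD)(F)$. Noncentral normal subgroups of $G(F)$ have finite index (Margulis--Prasad; see Chapter~9 of \cite{PlR}), so the centralizer of $C^S$ has finite index in $\widehat G^S$. By Schur's theorem, $[C^S,C^S]$ is finite. As $G$ is isotropic at all finite places, $G(\A_f^v)$ has no proper closed subgroup of finite index. So the centralizer surjects onto $G(\A^v_f)$, and $\widehat G^S$ acts trivially on $\Hom(C^S,\R/\Z)$. Finally, there is the standard exact sequence \cite{PR2}
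$$
\Hom(\widehat G^S,\R/\Z)\longrightarrow\Hom(C^S,\R/\Z)^{\widehat G^S}\longrightarrow M(S,G),
$$
where homomorphisms are continuous and $M(S,G)$ is the metaplectic kernel. The first term is finite because $G(F)$ has finite abelianization, and the last is finite by Theorem~2.7 of \cite{PR1}. Thus $C^S/[C^S,C^S]$ is finite as well.
\EPf

\begin{prop}\label{Bounded}
If $r\geqslant2$ in (\ref{Local}) and $C^S$ is finite, then $C$ has a smallest $v$--invariant open normal subgroup. This subgroup is normal in $\widehat G$.
\end{prop}

\Pf Let $C_0$ be the intersection of all $v$--invariant open normal subgroups of $C$. It is normal in $\widehat G$ because $G_v$ is normal in $G(\A_f)$. We must show that $\overline C=C/C_0$ is finite.

The group $G_v$ has no proper subgroup of finite index. So for each $v$--invariant $C_1$, the homomorphism $G_v\to{\rm Out}(C/C_1)$ is trivial. By compactness, the preimage of $G_v$ in $\overline G=\widehat G/C_0$ acts on $\overline C$ by inner automorphisms. The centralizer $J$ of $\overline C$ in this preimage is therefore a topological central extension of $G_v$, and it is normal in $\overline G$.

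By Prasad--Raghunathan \cite{PRag}, the group $G_v$ has a universal topological central extension, and its kernel is finite. The image of this extension in $J$ is $J'=[J,J]$. Thus $J'$ is a closed normal subgroup of $\overline G$ that surjects onto $G_v$ and meets $\overline C$ in a finite group. Now $\overline G/J'$ is an extension of $G(\A_f^v)$ by the profinite group $\overline C/(\overline C\cap J')$. The group $G(F)$ is dense in it, and its compact open subgroups pull back to $S$--arithmetic subgroups of $G(F)$. So it is a quotient of $\widehat G^S$, and $\overline C/(\overline C\cap J')$ is a quotient of $C^S$.
\EPf

\section{Covers of degree prime to $p$}

We fix a ramified place $v$ of residue characteristic $p$, with $r\geqslant2$ in (\ref{Local}). Our goal is the following statement, which needs no other assumption on $m$.

\begin{thm}\label{Invariance}
Let $C_1<C_2$ be open normal subgroups of $C$. If $C_2$ is $v$--invariant and $[C_2:C_1]$ is prime to $p$, then $C_1$ is $v$--invariant.
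\end{thm}

\subsection{The ordinary locus}

We first interpret the ball quotients as moduli spaces; see Sections~5 and~8 of \cite{Kot}. Changing $\tau$ and rescaling $h$, we may assume that $\tau$ is a positive involution. For any totally imaginary $\epsilon\in E^\times$, the alternating form $\psi={\rm Tr}_{D/\Q}(\epsilon h)$ makes $V$ into a PEL datum. Its Shimura variety parametrizes polarized abelian varieties $A$ with an action of $D$. For each embedding $\sigma\colon E\to\C$, the $\sigma$--eigenspace of ${\rm Lie}(A)$ has dimension $dn_\sigma$. Here $\{n_\sigma,n_{\bar\sigma}\}$ is $\{1,n\}$ over the noncompact place and $\{0,n+1\}$ over the others. Changing the sign of $\epsilon$ over a real place interchanges the corresponding $n_\sigma$ and $n_{\bar\sigma}$.

Let $\fp,\bar\fp$ be the places of $E$ above $v$. Identify $\C$ with $\C_p$ in such a way that an embedding $\sigma_1$ over the noncompact place induces $\fp$. The embeddings that induce $\fp$ lie over distinct real places. So we can choose $\epsilon$ with
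\begin{equation}\label{Type}
n_{\sigma_1}=1,\qquad n_\sigma=0\ \text{ for every other $\sigma$ inducing $\fp$.}
\end{equation}

Choose a $\tau$--stable order of $D$ that contains $\cO_E$ and is maximal at $\fp$ and $\bar\fp$. Choose a lattice in $V$ over this order on which $\psi$ is integral, and which is self-dual at $v$. Let $\mathfrak n$ be an ideal of $\cO_F$ that is prime to $v$ and divisible by a rational integer $n_0\geqslant3$ prime to $p$. For $j\geqslant0$, let $K_j<G(\A_f)$ be the group acting trivially on the lattice modulo $\mathfrak n$ and on its $v$--component modulo $p^j$. As $\mathfrak n$ and $j$ vary, these groups are cofinal. The variety $X_j=X_{K_j}$ is a connected component of the fine moduli space with a level-$\mathfrak n$ structure and a level-$p^j$ structure on $A[\fp^\infty]$. We write $\pi$ for any of the projections $X_{j'}\to X_j$.

At $\fp$ the order is a matrix ring over the maximal order $\cO_\Delta$ of $\Delta$ (we replace $\Delta$ by its opposite if necessary). So $A[\fp^\infty]$ is a power of a $p$--divisible group $\cG$ with an action of $\cO_\Delta$, and the polarization identifies $A[\bar\fp^\infty]$ with the dual of $A[\fp^\infty]$. The level structure is an isomorphism
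$$
\eta\colon p^{-j}\Lambda/\Lambda\longrightarrow\cG[p^j],
$$
where $\Lambda$ is a free $\cO_\Delta$--module of rank $r$ and $G_v={\rm SL}_\Delta(\Lambda[1/p])$. On the tower $(X_j)$, an element $g\in G_v$ acts by replacing $\eta$ with $\eta g$ and $A$ with the corresponding isogenous abelian variety.

By (\ref{Type}), the cotangent bundle $\omega_\cG$ has rank $\delta$, and over $X_j$ its fibers are simple modules over $\Delta\otimes_{F_v,\sigma_1}\C_p$. Choose a maximal subfield $F'\subset\Delta$ and an embedding $F'\to\C_p$ extending $\sigma_1$. The corresponding eigenspace of $\omega_\cG$ is a line bundle $\omega$. It comes from the tautological line bundle of ${\rm H}^n_\C\subset\C{\rm P}^n$. So it is ample, and every automorphic line bundle, in particular $\det\omega_A$, is a power of it.

The family $A$ has potentially good reduction at every discrete valuation. Otherwise, the toric part of a semistable reduction would have a nonzero $D$--module as its rational cocharacter space. It would then contribute at least $d^2$ to the dimension of each eigenspace of ${\rm Lie}(A)$, whereas the $\sigma_1$--eigenspace has dimension $d$.

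Descend $X_j$ to a large finite extension of $\Q_p$, and let $\cX_j$ be the normalization in $X_j$ of the integral Siegel moduli space of level $n_0$. By the previous paragraph, $\cX_j$ is projective. The maps $\cX_{j+1}\to\cX_j$ are finite. By normality, the endomorphisms of $A$ and the torsion sections given by $\eta$ extend over $\cX_j$. The Hodge bundle $\det\omega_A$ is ample on $\cX_0$ \cite{MB}, and we fix a very ample power $\cL$ of it. On the generic fiber, $\cL\cong\omega^a$ for some $a>0$.

Now fix a decomposition $\Lambda=\Lambda_1\oplus\Lambda_2$ into $\cO_\Delta$--modules, with $\Lambda_1$ of rank one, and put $V_i=\Lambda_i[1/p]$. A geometric point $x$ of $X_j^{\an}$ gives a $p$--divisible group $\cG_x$ over $\cO_\Bbbk$. Its connected part $\cG_x^0$ has dimension $\delta$, so
\begin{equation}\label{RankOne}
\text{the Tate module $T(\cG_x^0)$ is a nonzero $\cO_\Delta$--direct summand of $T(\cG_x)$.}
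\end{equation}
For $j\geqslant1$, define the \emph{ordinary locus}
$$
Z_j=\{x\in X_j^{\an}\ :\ \cG_x^0[p^j]=\eta(p^{-j}\Lambda_1/\Lambda_1)\}.
$$
By (\ref{RankOne}), it is equivalent to require that $\eta(y)$ have nonzero reduction for all $y\notin p^{-j}\Lambda_1/\Lambda_1$. Hence $Z_j$ is the generic fiber of an open formal subscheme $\cZ_j$ of the $p$--adic completion of $\cX_j$. In particular it is compact.

Let $X_\infty$ and $Z_\infty$ be the inverse limits of the compact Hausdorff spaces $X_j^{\an}$ and $Z_j$. Then $Z_\infty$ is the locus in $X_\infty$ where $T(\cG^0)=\eta(\Lambda_1)$. It surjects onto $Z_j$, because any direct summand of $\Lambda$ congruent to $\Lambda_1$ modulo $p^j$ is the image of $\Lambda_1$ under a unipotent element of $K_j$.

\subsection{A Lefschetz theorem}

\begin{prop}\label{Lefschetz}
If a cover $P\to X_j$ has a section over $Z_j$, then its pullback to $X_{j'}$ has a section for some $j'\geqslant j$.
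\end{prop}

\Pf Fix a compatible system of $p$--power roots of unity. Through $\eta$, each $e\in\Hom(\Lambda,\Z_p)$ defines a section of the Cartier dual of $\cG[p^i]$ over $X_i$. By normality this extends to a homomorphism $\cG[p^i]\to\mu_{p^i}$ over $\cX_i$. Pulling back the standard invariant differential of $\mu_{p^i}$ gives the Hodge--Tate section
$$
{\rm HT}(e)\in H^0(\cX_i,\omega_\cG/p^i).
$$
These sections are compatible as $i$ varies. At a geometric point $x$ of $X_\infty$, they converge to the derivative ${\rm HT}_x(e)$ of the homomorphism $e\colon\cG_x\to\mu_{p^\infty}$. In characteristic zero, a homomorphism of formal groups with zero derivative is trivial. So ${\rm HT}_x(e)=0$ exactly when $e$ vanishes on $T(\cG_x^0)$. By (\ref{RankOne}), $Z_\infty$ is therefore the locus where ${\rm HT}_x$ vanishes on the annihilator $\Lambda_1^\perp$ of $\Lambda_1$.

The span of ${\rm HT}_x(\Lambda_1^\perp)$ is stable under $\Delta$, so it is either zero or the whole fiber of $\omega_\cG$. It is thus enough to test the vanishing after projecting to $\omega$. The projected map is $F'$--linear, and $\Lambda_1^\perp[1/p]$ has dimension
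\begin{equation}\label{Count}
c=(r-1)\delta=n+1-\delta\leqslant n-1
\end{equation}
over $F'$. Choose an $F'$--basis $e_1,\dots,e_c\in\Lambda_1^\perp$. After multiplication by a power of $p$, the map ${\rm Sym}^a\omega_\cG\to\omega^a\cong\cL$ extends over $\cX_0$. Let $s_l\in H^0(\cX_i,\cL/p^i)$ be the image of ${\rm HT}(e_l)^a$, and define $f=\max_l|s_l|$ on $X_\infty$ by passing to the limit. The function $\max(f,|p|^i)$ comes from a continuous function on $X_i^{\an}$, so $f$ is continuous. Its zero set is $Z_\infty$.

By Lemma~\ref{Germ}, the given section extends to an open neighborhood $W$ of $Z_j$. By compactness, there is $i\geqslant j$ such that the set $\{f\leqslant|p|^i\}$ maps into $W$. Apply Lemma~\ref{Approx} to $s_1,\dots,s_c$ on $\cX_{i+1}$. We obtain $c$ algebraic sections of powers of $\cL$ on $X_{i+1}$ whose common zero set $H$ maps into $W$.

By (\ref{Count}) and Bertini's theorem, $H$ is nonempty and connected, and so is its preimage in any connected cover of $X_{i+1}$. The same holds after analytification. The section of $\pi^*P$ over $H^{\an}$ lies in one component $P'$ of $\pi^*P$. Being open and closed in the preimage of $H^{\an}$ in $P'$, it is all of that preimage. Hence $P'$ has degree one.
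\EPf

\subsection{Serre--Tate polydiscs}

The \'etale rank of $\cG$ is constant on $\cZ_j$. So there is an exact sequence $0\to\cG^0\to\cG\to\cG^{\rm et}\to0$ over $\cZ_j$, with $\cG^0$ a formal Lie group (Chapter~II of \cite{Mes}). Let $T$ be the Tate module of $\cG^{\rm et}$, and put
$$
\cH=\Hom_{\cO_\Delta}(T,\cG^0).
$$
This is a $p$--divisible formal Lie group over $\cZ_j$, a twisted form of $(\cG^0)^{r-1}$. Its generic fiber $q\colon B_j\to Z_j$ is a bundle of open unit polydiscs. The maximum $\|\xi\|$ of the absolute values of the coordinates of a point $\xi$ does not depend on the choice of formal coordinates, and
\begin{equation}\label{Contract}
\|p\xi\|\leqslant\max\left(|p|\,\|\xi\|,\ \|\xi\|^2\right).
\end{equation}
For $\rho<1$ in $|\C_p^\times|$, let $B_j(\rho)$ be the bundle of closed polydiscs $\|\xi\|\leqslant\rho$.

We now construct a map $\theta_j\colon B_j\to X_j^{\an}$. Work over an affine open set ${\rm Spf}\,R$ of $\cZ_j$ on which $\cH={\rm Spf}\,R'$, with $R'$ a power series ring over $R$. Let $\xi\colon T\to\cG^0$ be the universal point of $\cH$, and set
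$$
\cG_\xi=\left(\cG\times_{\cG^{\rm et}}T[1/p]\right)\Big/\left\{(p^j\xi(y),y)\ :\ y\in T\right\}.
$$
This is an extension of $\cG^{\rm et}$ by $\cG^0$, and hence a $p$--divisible group with an action of $\cO_\Delta$. It reduces to $\cG$ when $\xi=0$. For $y\in p^{-j}T$, the formula $(g,y)\mapsto(g+\xi(p^jy),y)$ defines an isomorphism $\cG[p^j]\cong\cG_\xi[p^j]$, by which we transport $\eta$.

Deform $A[\fp^\infty]$ to the corresponding power of $\cG_\xi$, deform $A[\bar\fp^\infty]$ to its dual, and keep the rest of $A[p^\infty]$ constant. By the Serre--Tate theorem (Theorem~1.2.1 of \cite{Kat}), this deforms $A$ together with its endomorphisms and polarization. Being polarized, the deformation algebraizes over $R'$. The level-$\mathfrak n$ structure carries over because $\mathfrak n$ is prime to $v$. We thus get a map from ${\rm Spec}\,R'[1/p]$ to the moduli space. On generic fibers these maps glue to a map $\theta_j$, which is the inclusion of $Z_j$ along the zero section. It lands in $X_j^{\an}$ because polydiscs are connected. By construction,
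\begin{equation}\label{Proj}
\pi(\theta_{j+1}(z,\xi))=\theta_j(\pi(z),p\xi).
\end{equation}

We need to know how $\theta_j$ interacts with two kinds of elements of $G_v$. The first are the unipotent elements $1+u$ with $u\in\Hom_\Delta(V_2,V_1)$. The second is the element $t$ that acts by $p^{1-r}$ on $V_1$ and by $p$ on $V_2$. It induces maps $t\colon X_{j'}\to X_j$ for $j'\geqslant j+r$.

\begin{lem}\label{Hecke}
Let $z$ be a geometric point of $Z_\infty$, and identify $T_z$ with $\Lambda_2$ by means of $\eta$.
\begin{itemize}
\item[(a)] The image of $z\cdot(1+u)$ in $X_j$ is $\theta_j(z,\xi_u)$, where $\xi_u\in\cH_z$ is the torsion point $y\mapsto\eta(p^{-j}uy)$.
\item[(b)] The point $zt$ lies in $Z_\infty$. There is an isomorphism of formal groups $\cH_z\cong\cH_{zt}$ under which $t(\theta_{j'}(z,\xi))=\pi(\theta_{j'}(zt,p^r\xi))$ in $X_j$, for all $j'\geqslant j+r$.
\end{itemize}
\end{lem}

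\Pf Let $\widetilde\cG=\varprojlim_p\cG_z$, viewed as a sheaf on $\cO_\Bbbk$--algebras in which $p$ is nilpotent, and define $\widetilde\cG^0$ in the same way. Through $\eta$ we have
$$
V_1\subset\widetilde\cG^0,\qquad\widetilde\cG=\widetilde\cG^0\oplus V_2,\qquad\cG_z=\widetilde\cG/\Lambda .
$$
Put $\widetilde\cH=\Hom_\Delta(V_2,\widetilde\cG^0)$ and $U_0=\Hom_{\cO_\Delta}(\Lambda_2,\Lambda_1)$, so that $\cH_z=\widetilde\cH/U_0$. We regard a point $\tilde\xi\in\widetilde\cH(\cO_\Bbbk)$ as an endomorphism of $\widetilde\cG$ that vanishes on $\widetilde\cG^0$, and we let $\xi_j$ be the class of $p^{-j}\tilde\xi$ in $\cH_z$. For given $j$, every $\cO_\Bbbk$--point of $\cH_z$ is of this form.

By (\ref{Proj}), the points $\theta_j(z,\xi_j)$ define a point $\Theta(z,\tilde\xi)$ of $X_\infty$. The fiber product in the definition of $\cG_\xi$ is $\widetilde\cG/\Lambda_1$. So $\Theta(z,\tilde\xi)$ has $p$--divisible group $\widetilde\cG/(1+\tilde\xi)\Lambda$, with level structure induced by $1+\tilde\xi$. Choose a nonzero nonunit $\varpi\in\cO_\Bbbk$ dividing $p$, modulo which $\xi_0$ vanishes. Modulo $\varpi$, the abelian scheme of $\Theta(z,\tilde\xi)$ is identified with $A_z$ by an isomorphism inducing the identity of $\widetilde\cG$.

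For $\tilde\xi=u$, the same description applies to the Hecke translate $z\cdot(1+u)$. By uniqueness in the Serre--Tate theorem the two points coincide. This proves (a).

The point $zt$ has $p$--divisible group $\widetilde\cG/t\Lambda$. So it lies in $Z_\infty$, and it has the same $\widetilde\cG$, $\widetilde\cG^0$, $V_2$ and $\widetilde\cH$ as $z$. Both $\Theta(z,\tilde\xi)\cdot t$ and $\Theta(zt,\tilde\xi)$ have $p$--divisible group $\widetilde\cG/(1+\tilde\xi)t\Lambda$ and level structure $(1+\tilde\xi)t$. Modulo $\varpi$, both are identified with $A_{zt}$ compatibly with $\widetilde\cG$. As before, it follows that
$$
\Theta(z,\tilde\xi)\cdot t=\Theta(zt,\tilde\xi).
$$
Now $\cH_{zt}=\widetilde\cH/\Hom_{\cO_\Delta}(t\Lambda_2,t\Lambda_1)=\widetilde\cH/p^{-r}U_0$, and multiplication by $p^r$ identifies this with $\cH_z$. At level $j$, the last identity therefore reads $t(\theta_{j'}(z,\xi))=\theta_j(zt,p^{r+j'-j}\xi)$. With (\ref{Proj}), this gives (b).
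\EPf

We say that a cover $Y\to X_j$ is \emph{split on polydiscs} if $\theta_j^*Y$ is split over every geometric fiber of $B_j(\rho)\to Z_j$, for every $\rho<1$.

\begin{lem}\label{InvToSplit}
Let $Y\to X_j$ be a cover, and suppose that $t^*Y\cong\pi^*Y$ over $X_{j'}$, where $j'\geqslant j+r$. Then the cover $Y'=\pi^*Y$ of $X_{j'}$ is split on polydiscs.
\end{lem}

\Pf The covers $\theta_{j'}^*Y'$ and $q^*Y'$ agree along the zero section. By Lemma~\ref{Germ}, applied to the cover of isomorphisms between them, they agree on a neighborhood of it. As $Z_{j'}$ is compact, this neighborhood contains $B_{j'}(\rho)$ for some $\rho>0$. So $\theta_{j'}^*Y'$ is split on the polydisc of radius $\rho$ over every geometric point $z$ of $Z_\infty$.

Suppose that this last statement holds for some radius $\rho$. Apply it at $zt$ and use Lemma~\ref{Hecke}(b). We find that $\theta_{j'}^*t^*Y$ is split on the subset $\|p^r\xi\|\leqslant\rho$ of the polydisc over $z$. By (\ref{Contract}), this subset contains the polydisc of radius $\rho'=\min(\rho/|p|,\sqrt\rho)$. Since $t^*Y\cong Y'$, the statement holds for $\rho'$. The iterates of $\rho\mapsto\rho'$ tend to $1$, and $Z_\infty$ surjects onto $Z_{j'}$, so the lemma follows.
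\EPf

\begin{lem}\label{SplitToInv}
If a cover $Y\to X_j$ is split on polydiscs and $u\in\Hom_\Delta(V_2,V_1)$, then $(1+u)^*Y\cong\pi^*Y$ over $X_{j'}$ for all large $j'$.
\end{lem}

\Pf Take $i\geqslant j$ so large that $p^{i-j}u$ is integral and $1+u$ induces a map $X_i\to X_j$. The point $\xi_u$ of Lemma~\ref{Hecke}(a) then depends only on the level-$p^i$ structure. So it defines a map $\xi_u\colon Z_i\to B_j$ over $Z_j$. Its image is compact, and hence lies in some $B_j(\rho)$. On $B_j(\rho)$ we have $\theta_j^*Y\cong q^*Y$ by Lemma~\ref{Discs}(a). Pulling back by $\xi_u$ and using Lemma~\ref{Hecke}(a), we obtain $(1+u)^*Y\cong\pi^*Y$ over $Z_i$. Now apply Proposition~\ref{Lefschetz} to the cover ${\rm Isom}((1+u)^*Y,\pi^*Y)$ of $X_i$.
\EPf

\subsection{Proofs of the main results}

{\em Proof of Theorem~\ref{Invariance}}. Fix a decomposition $\Lambda=\Lambda_1\oplus\Lambda_2$ as above. For suitable $\mathfrak n$ and $j$, the map of $C$--sets $C/C_1\to C/C_2$ comes from covers $Y_1\to Y_2\to X_j$, where $Y_1\to Y_2$ is Galois with group $C_2/C_1$. Since $C_2$ is $v$--invariant, we may choose $\mathfrak n$ so that moreover $t^*Y_2\cong\pi^*Y_2$ over some $X_{j'}$.

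By Lemma~\ref{InvToSplit}, the pullback of $Y_2$ to $X_{j'}$ is split on polydiscs. Over each such polydisc, $Y_1$ is thus a disjoint union of Galois covers of degree prime to $p$. By Lemma~\ref{Discs}(b), the pullback of $Y_1$ is also split on polydiscs. By Lemma~\ref{SplitToInv}, every element $1+u$ fixes the isomorphism class of the $C$--set $C/C_1$, and hence fixes $C_1$. Since the decomposition of $\Lambda$ was arbitrary, $C_1$ is fixed by all elementary matrices. These generate $G_v={\rm SL}_r(\Delta)$.
\EPf

{\em Proof of Theorem~\ref{Main}}. By Propositions~\ref{Kneser} and~\ref{Bounded}, for each ramified place $v$ there is a smallest $v$--invariant open normal subgroup of $C$. It is normal in $\widehat G$, so it is $v'$--invariant for every other ramified place $v'$. Hence it does not depend on $v$; call it $C_0$.

Suppose that $v$ lies above $p$ and that $C_0$ has a proper open normal subgroup of index prime to $p$. The intersection $C_1$ of the $C$--conjugates of this subgroup is open and normal in $C$, and its index in $C_0$ is still prime to $p$. By Theorem~\ref{Invariance} it is $v$--invariant, which contradicts the minimality of $C_0$.

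If $D$ ramifies above two primes, it follows that $C_0$ has no continuous quotient of prime order. So $C_0$ is topologically perfect, and it has trivial image in every prosolvable quotient of $C$.
\EPf

{\em Proof of Corollary~\ref{Solvable}}. Since $C/C_0$ is finite, $\widehat G$ has a compact open subgroup whose intersection with $C$ is $C_0$. Take it with small image in $G(\A_f)$, and let $\Gamma_0$ be its intersection with $G(F)$. If $\Gamma$ is a congruence subgroup of $\Gamma_0$ and $K$ is its closure in $G(\A_f)$, then the profinite completion of $\Gamma$ fits into an exact sequence
$$
1\longrightarrow C_0\longrightarrow\widehat\Gamma\longrightarrow K\longrightarrow1 .
$$
As $C_0$ is topologically perfect, $\widehat\Gamma$ and $K$ have the same prosolvable quotients. This proves (i).

The group $K$ has an open subgroup $\prod_wK_w$ in which every factor has finite abelianization and almost all factors are perfect. So $K$ has finite abelianization. Since $\Gamma$ is finitely generated, this gives (ii). In a pro-$\ell$ quotient of $K$, the product of the factors with $w\nmid\ell$ has finite image. The product of the remaining factors is $\ell$--adic analytic, which gives (iii).
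\EPf

{\em Proof of Corollary~\ref{Rigid}}. Let $\varphi$ be the given homomorphism. By Chebotarev's theorem, $k$ has a prime $\lambda$ of residue characteristic $\ell\neq p$ whose Frobenius generates the cyclic group ${\rm Gal}(k(\zeta_p)/k)$, and such that the image of $\varphi$ lies in ${\rm GL}_N(\cO_\lambda)$. The norm of $\lambda$ has order greater than $N$ modulo $p$, so ${\rm GL}_N(\cO_\lambda)$ has order prime to $p$. By Theorem~\ref{Main}, the extension of $\varphi$ to the profinite completion kills $C_0$. So, on a finite-index subgroup, $\varphi$ extends continuously to a compact open subgroup of $G(\A_f)$.

We conclude as in Section~16 of \cite{BMS}. After shrinking, this open subgroup is a product and its image is a torsion-free pro-$\ell$ group. The extension then factors through the components above $\ell$, where it is analytic. Since $G$ is semisimple and simply connected, its derivative integrates to an algebraic representation of ${\rm Res}_{F/\Q}G$ over $k_\lambda$. This representation agrees with $\varphi$ on a finite-index subgroup. That subgroup is Zariski dense, so the representation is defined over $k$.
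\EPf

\begin{rmk}\label{Limits}
We record where each hypothesis was used.
\begin{itemize}
\item[(a)] Ramification of $D$ is what gives the inequality (\ref{Count}). If $\delta=1$, the ordinary locus is cut out by $n$ equations and $H$ may be a finite set. This is consistent with the theorems of Kazhdan and Shimura.
\item[(b)] The assumption $m\geqslant4$ was used only in Proposition~\ref{Kneser}. Suppose that $r\geqslant2$ at $v$, and that $C^S$ is finite, as the higher-rank part of Serre's conjecture predicts. Then the conclusion of Theorem~\ref{Main} holds for the prime below $v$. This would cover, for instance, quaternionic lattices in $\SU(3,1)$.
\item[(c)] For a second-type lattice in $\SU(2,1)$ we have $r=1$ at every ramified place. Then $G_v$ is compact and contains no unipotent elements, and the argument gives no information.
\end{itemize}
\end{rmk}

\frenchspacing
\end{document}
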